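\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\LUC}{\mathrm{LUC}}
\newcommand{\RUC}{\mathrm{RUC}}
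\newcommand{\SUC}{\mathrm{SUC}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\Cs}{{$C^*$-al\-ge\-bra}}

\title{Limit traces and strong amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We show that a \Cs{} is strongly amenable in the sense of Johnson if and only if it is nuclear and each of its non-zero unital quotients admits a tracial state. Strong amenability and symmetric amenability therefore agree for \Cs s, which answers a question of Ozawa. We also determine when the unitary group of a unital \Cs{} is skew-amenable in the weak topology. Neither result assumes simplicity, separability, or anything about the size of the trace simplex.
\end{abstract}

\section{Introduction}

Our aim is to identify the strongly amenable \Cs s. Johnson introduced amenability and strong amenability together in 1972, \cite{Joh72}. Connes and Haagerup showed that the first property is the same as nuclearity. The second is more restrictive, because it forces every unital quotient to carry a trace. We prove that there is no further obstruction (Theorem~\ref{thm:main}). The same argument decides when the unitary group of a \Cs{} is skew-amenable in the weak topology (Theorem~\ref{thm:skew}).

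A related idea appears in the paper \cite{MR} of Milh\o j and R\o rdam. A trace can appear in an ultraproduct although it is present in none of the terms. It is enough that the terms carry \emph{almost traces}, that is, states which are nearly tracial on finitely many elements prescribed in advance. Something similar happens for the averages of a single state over its unitary orbit.

The closest earlier work is due to Ozawa, \cite{Oz13,Oz23}, and the device of combining F\o lner sets with Dixmier averaging is his. In \cite{Oz23} the F\o lner set is chosen first, and it must then be good for all traces at once. We pass to the limit trace first, after which only that one trace matters. This change of order is the new step, and it removes all restrictions on the trace simplex.

Section 2 recalls the relevant notions of amenability and states the two questions that we answer. Almost traces in a unitary orbit are the subject of Section 3. In Section 4 we use their limits to construct invariant means on the unitary group. Section 5 contains the characterization of strong amenability and some of its consequences.

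\section{Amenability of $C^*$-algebras and their unitary groups}

All \Cs s are unital and non-zero unless we say otherwise, and a \emph{trace} is a tracial state. Following Murphy, \cite{Mur}, we say that $\cA$ has the \emph{QTS property} if every non-zero quotient of $\cA$ admits a trace.

The projective tensor product $\cA \pt \cA$ is a Banach $\cA$-bimodule with $a(x \otimes y)b = ax \otimes yb$. Its dual is the space of bounded bilinear forms on $\cA$. An \emph{approximate diagonal} is a bounded net $\{\Delta_i\}$ in $\cA \pt \cA$ such that $\|a\Delta_i - \Delta_i a\| \to 0$ for all $a \in \cA$, and whose image under $x \otimes y \mapsto xy$ converges to $1$. One calls $\cA$ \emph{amenable} if it has an approximate diagonal. Equivalently, every bounded derivation from $\cA$ into the dual of a unital Banach $\cA$-bimodule is inner. If the $\Delta_i$ can be taken invariant under the flip $x \otimes y \mapsto y \otimes x$, then $\cA$ is \emph{symmetrically amenable}, \cite{Joh96}.

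\begin{theorem}[Connes, Haagerup, \cite{Con78}, \cite{Haa83}] \label{thm:CH}
A \Cs{} is amenable if and only if it is nuclear.
\end{theorem}

\begin{definition}[Johnson, \cite{Joh72}] \label{def:strong}
A \Cs{} $\cA$ is \emph{strongly amenable} if, for every unital Banach $\cA$-bimodule $X$ and every bounded derivation $D \colon \cA \to X^*$, there is an element $\xi$ in the weak$^*$ closed convex hull of $\{D(u)u^* : u \in \cU(\cA)\}$ such that $D(a) = \xi a - a \xi$ for all $a \in \cA$. A non-unital \Cs{} is strongly amenable if its unitization is.
\end{definition}

\noindent Bunce, \cite{Bun}, gave several reformulations of this property, among them a fixed point theorem. Type I \Cs s are strongly amenable, and the class is closed under inductive limits and under crossed products by discrete amenable groups, \cite{Joh72}, \cite{Ros}. Rosenberg showed in \cite{Ros} that the Cuntz algebras $\cO_n$ are amenable but not strongly amenable.

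\begin{theorem}[Ozawa, \cite{Oz13}] \label{thm:Oz}
A \Cs{} is symmetrically amenable if and only if it is nuclear and has the QTS property.
\end{theorem}

\noindent Strong amenability implies symmetric amenability, and the converse was left open in \cite{Oz13}:

\begin{question}[Ozawa] \label{q:strong}
Is every symmetrically amenable \Cs{} strongly amenable?
\end{question}

\noindent We turn to the unitary group $G = \cU(\cA)$. A \emph{mean} is a state on $\ell^\infty(G)$, and we write $m_u f(u)$ for $m(f)$ when the variable needs to be displayed. An \emph{average} is a mean given by a finitely supported probability measure. The averages are weak$^*$ dense in the compact convex set of all means. For $f \in \ell^\infty(G)$, $a \in G$, and a mean $m$, put
$${}_af(u) = f(au), \qquad f_a(u) = f(ua), \qquad \check f(u) = f(u^*), \qquad \check m(f) = m(\check f).$$
We say that $m$ is \emph{left invariant on} a subset $Y$ of $\ell^\infty(G)$ if $m({}_af) = m(f)$ for all $f \in Y$ and all $a \in G$. Right invariance is defined likewise. Since states extend, nothing is lost by defining all means on the whole of $\ell^\infty(G)$.

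For a positive functional $\varphi$ on $\cA$, put $\|x\|_\varphi = \varphi(x^*x)^{1/2}$. Let $\LUC_\varphi$, $\RUC_\varphi$ and $\SUC_\varphi$ be the spaces of bounded functions on $G$ that are uniformly continuous for the pseudometrics
$$\|u-v\|_\varphi, \qquad \|u^*-v^*\|_\varphi, \qquad d_\varphi(u,v) = \big(\|u-v\|_\varphi^2 + \|u^*-v^*\|_\varphi^2\big)^{1/2},$$
respectively. These spaces increase with $\varphi$ and do not change when $\varphi$ is rescaled. Denote their unions over all $\varphi$ by $\LUC$, $\RUC$ and $\SUC$. The space $\SUC$ contains the other two. It is invariant under $f \mapsto \check f$, and also under left and right translations, since a translation only replaces $\varphi$ by a unitary conjugate in one of the two terms of $d_\varphi$. If $\tau$ is a trace, then $\LUC_\tau = \RUC_\tau$.

With the weak topology $\sigma(\cA,\cA^*)$, the group $G$ is a topological group in which the sets $\{w : \|w-1\|_\varphi < \delta\}$ form a neighbourhood basis at $1$. We have
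$$\|u^*v-1\|_\varphi = \|u-v\|_\varphi, \qquad \|vu^*-1\|_\varphi = \|u^*-v^*\|_\varphi,$$
and countably many positive functionals are always dominated by multiples of a single one. Hence $\LUC$ and $\RUC$ are precisely the bounded left and right uniformly continuous functions on $G$. The group is \emph{amenable} if some mean is left invariant on $\RUC$. It is \emph{skew-amenable}, cf.\ \cite{Pes}, if some mean is left invariant on $\LUC$.

\begin{theorem}[de la Harpe, Paterson, \cite{dlH}, \cite{Pat}] \label{thm:HP} \mbox{}
\begin{enumerate}
\item[\rm(i)] A von Neumann algebra is injective if and only if its unitary group is amenable in the ultraweak topology.
\item[\rm(ii)] A \Cs{} is nuclear if and only if its unitary group is amenable in the weak topology.
\end{enumerate}
\end{theorem}

\noindent The means in this theorem come from Haar measure on the unitary groups of finite dimensional subalgebras of the von Neumann algebra, respectively, of $\cA^{**}$. What makes this work is that $\|(au)^* - (bu)^*\|_\varphi = \|a^*-b^*\|_\varphi$ does not depend on $u$. The quantity $\|au-bu\|_\varphi$ does depend on $u$, unless $\varphi$ is a trace. This is the difficulty behind both Question~\ref{q:strong} and the next question.

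\begin{question} \label{q:skew}
For which \Cs s $\cA$ is $\cU(\cA)$ skew-amenable in the weak topology?
\end{question}

\noindent Alekseev, Schmidt and Thom, \cite{AST}, conjectured that a nuclear \Cs{} with the QTS property has a unitary group which is amenable in the norm topology. This predicts both strong amenability and skew-amenability for such algebras. Ozawa, \cite{Oz23}, proved that a simple \Cs{} with a unique trace $\tau$ has a skew-amenable unitary group if $\pi_\tau(\cA)''$ is hyperfinite. His argument rests on a F\o lner condition for the uniform $2$-norm $\sup_\tau \|\cdot\|_\tau$, and it extends to algebras with the QTS property and finitely many extremal traces. To our knowledge both questions have remained open in general.

\section{Almost traces in a unitary orbit}

For a positive functional $\varphi$ on $\cA$ and a mean $m$, define a positive functional $\varphi_m$ by
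$$\varphi_m(x) = m_u \, \varphi(u^*xu), \qquad x \in \cA.$$
The following is the notion of \cite[Definition 5.3]{MR}, with the states restricted to the averages of a given one.

\begin{definition}
The orbit of a state $\varphi$ \emph{carries almost traces} if, for all $x_1, \dots, x_N \in \cA$ and all $\ep > 0$, there is an average $\mu$ such that
$$|\varphi_\mu(x_j^*x_j - x_jx_j^*)| \le \ep, \qquad j = 1, \dots, N.$$
\end{definition}

\noindent The next lemma is a form of the Dixmier approximation theorems of Haagerup--Zsid\'o, \cite{HZ}, and Ozawa, \cite{Oz13}. See also the work of Archbold--Robert--Tikuisis, \cite{ART}, on unitary orbits of states. We include the short proof.

\begin{lemma} \label{lm:Dix}
Suppose that $\cA$ has the QTS property. Let $a \in \cA$ be a self-adjoint element on which all traces vanish. Then $\inf_{u \in G} \varphi(u^*au) \le 0$ for every state $\varphi$ on $\cA$.
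\end{lemma}

\begin{proof}
Put $\cM = \cA^{**}$ and regard $\varphi$ as a normal state on $\cM$. Each unitary in $\cM$ is an exponential, so $G$ is $\sigma$-strong$^*$ dense in $\cU(\cM)$ by Kaplansky's density theorem. It therefore suffices to find, for each $\ep > 0$, an element $b \le 2\ep$ in the norm closed convex hull of $\{u^*au : u \in \cU(\cM)\}$.

Let $z$ be the central projection for which $\cM z$ is finite and $\cN = \cM(1-z)$ is properly infinite (either summand may be zero). Averages over $\cU(\cM z)$ and over $\cU(\cN)$ can be combined by taking the product measure, so we may treat the two summands separately.

Let $E$ be the center-valued trace on $\cM z$. By Dixmier's theorem, $E(az)$ lies in the norm closed convex hull of the unitary orbit of $az$. For each state $\rho$ on the center of $\cM z$, the functional $x \mapsto \rho(E(xz))$ is a trace on $\cA$. Hence $E(az) = 0$, which takes care of the finite summand.

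We now work in $\cN$. We write $1$ for its unit and $a$ for $a(1-z)$. Let $e$ be the spectral projection of $a$ for the interval $(-\infty,\ep]$. Suppose that $e$ belongs to a proper closed two-sided ideal $J$ of $\cN$. Then the image of $\cA$ in $\cN/J$ is a non-zero quotient of $\cA$ in which $a \ge \ep$. A trace on that quotient gives a trace on $\cA$ which does not vanish on $a$, a contradiction. Hence $e$ is full, and $1$ is subequivalent to a direct sum of finitely many copies of $e$.

If $p$ is a non-zero central projection in $\cN$, then $p$ is infinite, and so $ep$ is infinite. Thus $e$ is properly infinite, and it dominates any finite direct sum of copies of $1$. Choose $k \ge \|a\|/\ep$ and pairwise orthogonal projections $f_1, \dots, f_k \le e$, each equivalent to $1-e$. Let $u_j \in \cN$ be a self-adjoint unitary exchanging $1-e$ and $f_j$. Since $a \le \ep + \|a\|(1-e)$, we get
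$$\frac1k \sum_{j=1}^k u_j a u_j \;\le\; \ep + \frac{\|a\|}{k}\sum_{j=1}^k f_j \;\le\; 2\ep.$$
This takes care of the properly infinite summand.
\end{proof}

\begin{proposition} \label{prop:limit}
For a \Cs{} $\cA$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\cA$ has the QTS property,
\item[\rm(ii)] the orbit of every state on $\cA$ carries almost traces,
\item[\rm(iii)] for every state $\varphi$ on $\cA$ there is a mean $m$ such that $\varphi_m$ is a trace.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) $\Rightarrow$ (ii). Let $\varphi$ and $x_1, \dots, x_N$ be given, and put $c_j = x_j^*x_j - x_jx_j^*$. As $\mu$ runs through the averages, the points $(\varphi_\mu(c_1), \dots, \varphi_\mu(c_N))$ form a convex subset of $\R^N$. If $0$ were not in its closure, then some real linear combination $a$ of the $c_j$ would satisfy $\varphi(u^*au) \ge 1$ for all $u \in G$. All traces vanish on $a$, so this contradicts Lemma~\ref{lm:Dix}.

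(ii) $\Rightarrow$ (iii). We argue as in \cite[Lemma 5.4]{MR}. Let $I$ be the directed set of pairs $i = (\cF,\ep)$, where $\cF \subset \cA$ is finite and $\ep > 0$. For each $i$ choose an average $\mu_i$ with $|\varphi_{\mu_i}(x^*x-xx^*)| \le \ep$ for $x \in \cF$. Let $\omega$ be an ultrafilter on $I$ containing all tails, and put $m = \lim_\omega \mu_i$. Then $\varphi_m(x^*x) = \varphi_m(xx^*)$ for all $x \in \cA$.

(iii) $\Rightarrow$ (i). Given a proper closed two-sided ideal $J$, take a state $\varphi$ that vanishes on $J$. Then $\varphi_m$ vanishes on $J$ for every mean $m$.
\end{proof}

\begin{remark}
The trace $\varphi_m$ constructed above is the restriction to $\cA$ of the limit state $\lim_\omega \varphi_{\mu_i}$ on the ultrapower $\prod_\omega \cA$. In general it exists only in the limit. Suppose, for example, that $\cA$ is simple and infinite dimensional and that $\varphi$ is pure. Then each $\varphi_{\mu_i}$ extends to a normal state on the traceless algebra $\pi_\varphi(\cA)'' = B(H)$, so none of these states is a trace.
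\end{remark}

\section{Limit traces and invariant means}

Given a mean $m$, define a unital positive map $T_m$ on $\ell^\infty(G)$ by
$$(T_mf)(w) = m_u \, f(wu), \qquad w \in G.$$
It commutes with left translations. If $n$ is another mean, then so is $n * m := n \circ T_m$. The next lemma says that $T_m$ replaces $\varphi$ by $\varphi_m$ in the troublesome one of the two pseudometrics and leaves the other alone.

\begin{lemma} \label{lm:transfer}
Let $m$ be a mean and let $\varphi$ be a state on $\cA$.
\begin{enumerate}
\item[\rm(i)] $T_m(\SUC_\varphi) \subseteq \SUC_{\varphi+\varphi_m}$. In particular, $T_m(\SUC) \subseteq \SUC$.
\item[\rm(ii)] If $\tau = \varphi_m$ is a trace, then $T_m(\SUC_\varphi) \subseteq \RUC_{\varphi+\tau}$ and $T_m(\LUC_\varphi) \subseteq \RUC_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f \in \SUC_\varphi$ and $\ep > 0$. Choose $\delta > 0$ such that $|f(u)-f(v)| \le \ep$ whenever $d_\varphi(u,v) \le \delta$, and put $C = 2\|f\|_\infty/\delta^2$. Then
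$$|f(u) - f(v)| \le \ep + C\, d_\varphi(u,v)^2, \qquad u,v \in G.$$
Take $w,w' \in G$ and put $x = w-w'$. For every $u \in G$ we have
$$d_\varphi(wu,w'u)^2 = \varphi(u^*x^*xu) + \varphi(xx^*).$$
Applying $m$ in the variable $u$ gives
\begin{equation} \label{eq:key}
|(T_mf)(w) - (T_mf)(w')| \le \ep + C\big(\varphi_m(x^*x) + \varphi(xx^*)\big).
\end{equation}
This proves (i). If $\varphi_m = \tau$ is a trace, then the right-hand side of \eqref{eq:key} equals $\ep + C\|x^*\|_{\varphi+\tau}^2$, so $T_mf \in \RUC_{\varphi+\tau}$. If $f \in \LUC_\varphi$, then the same computation gives \eqref{eq:key} without the term $\varphi(xx^*)$, so $T_mf \in \RUC_\tau$.
\end{proof}

\begin{lemma} \label{lm:one-trace}
Let $\tau$ be a trace on $\cA$. There is a mean which is left invariant on $\RUC_\tau$ if and only if $\pi_\tau(\cA)''$ is injective.
\end{lemma}

\begin{proof}
Put $\cM = \pi_\tau(\cA)''$. The metric $\|u-v\|_\tau$ on $\cU(\cM)$ is bi-invariant and defines the ultraweak topology, so it defines both the left and the right uniformity. By Kaplansky's density theorem, $\pi_\tau(G)$ is dense in $\cU(\cM)$. Hence $f \mapsto f \circ \pi_\tau$ identifies the bounded uniformly continuous functions on $\cU(\cM)$ with $\RUC_\tau$.

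For such a function $f$, the map $a \mapsto {}_af$ is norm continuous on $\cU(\cM)$. A state on these functions that is left invariant under $\pi_\tau(G)$ is therefore left invariant under all of $\cU(\cM)$. So the mean in question exists if and only if $\cU(\cM)$ is amenable, and Theorem~\ref{thm:HP}~(i) applies.
\end{proof}

\noindent We can now answer Question~\ref{q:skew}. The ``only if'' part is known, cf.\ \cite{AST} and \cite{Oz23}.

\begin{theorem} \label{thm:skew}
The unitary group of a unital \Cs{} $\cA$ is skew-amenable in the weak topology if and only if $\cA$ has the QTS property and $\pi_\tau(\cA)''$ is injective for every trace $\tau$ on $\cA$.
\end{theorem}

\begin{proof}
``If''. Let $\varphi$ be a state. By Proposition~\ref{prop:limit} there is a mean $m$ such that $\tau = \varphi_m$ is a trace. By Lemma~\ref{lm:one-trace} there is a mean $n$ which is left invariant on $\RUC_\tau$. For $f \in \LUC_\varphi$ we have $T_mf \in \RUC_\tau$ by Lemma~\ref{lm:transfer}~(ii), and so
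$$(n*m)({}_af) = n\big({}_a(T_mf)\big) = n(T_mf) = (n*m)(f), \qquad a \in G.$$
Thus the weak$^*$ compact set $K_\varphi$ of means that are left invariant on $\LUC_\varphi$ is non-empty. Since $K_{(\varphi+\psi)/2} \subseteq K_\varphi \cap K_\psi$, the sets $K_\varphi$ have a common point. That mean is left invariant on $\LUC$.

``Only if''. Let $m$ be left invariant on $\LUC$, and let $\varphi$ be a state. For $x \in \cA$, the function $u \mapsto \varphi(u^*xu)$ belongs to $\LUC_\varphi$, because
$$|\varphi(u^*xu) - \varphi(v^*xv)| \le 2\|x\| \, \|u-v\|_\varphi.$$
It follows that $\varphi_m(a^*xa) = \varphi_m(x)$ for all $a \in G$, so $\varphi_m$ is a trace. Hence $\cA$ has the QTS property by Proposition~\ref{prop:limit}. For each trace $\tau$ we have $\RUC_\tau = \LUC_\tau \subseteq \LUC$, so $\pi_\tau(\cA)''$ is injective by Lemma~\ref{lm:one-trace}.
\end{proof}

\noindent For nuclear \Cs s a single mean works for both uniformities and on both sides:

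\begin{theorem} \label{thm:two-sided}
Let $\cA$ be a nuclear \Cs{} with the QTS property. Then there is a mean $\nu$ with $\check\nu = \nu$ which is both left and right invariant on $\SUC$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:HP}~(ii) there is a mean $n$ which is left invariant on $\RUC$. Given a state $\varphi$, choose a mean $m$ such that $\varphi_m$ is a trace. Then $T_m(\SUC_\varphi) \subseteq \RUC$ by Lemma~\ref{lm:transfer}~(ii), so $n*m$ is left invariant on $\SUC_\varphi$. The compactness argument in the proof of Theorem~\ref{thm:skew} now yields a mean $\lambda$ which is left invariant on all of $\SUC$.

The mean $\check\lambda$ is right invariant on $\SUC$. Put $\sigma = \lambda * \check\lambda$, and let $f \in \SUC$ and $a \in G$. By Lemma~\ref{lm:transfer}~(i) we have $T_{\check\lambda}f \in \SUC$, whence $\sigma({}_af) = \sigma(f)$. For each $w \in G$ we also have
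$$(T_{\check\lambda}f_a)(w) = \check\lambda\big(({}_wf)_a\big) = \check\lambda({}_wf) = (T_{\check\lambda}f)(w),$$
whence $\sigma(f_a) = \sigma(f)$. So $\sigma$ is left and right invariant on $\SUC$, and then the same holds for $\check\sigma$. Take $\nu = (\sigma + \check\sigma)/2$.
\end{proof}

\begin{remark} \label{rem:order}
In finite terms, the choices are made in the following order. The state $\varphi$ determines a net of almost traces $\varphi_{\mu_i}$ and a limit trace $\tau$. One then chooses a F\o lner set for the single seminorm $x \mapsto \|x^*\|_{\varphi+\tau}$. This set produces finitely many errors $x$. Only then is the index $i$ chosen, so that $\varphi_{\mu_i}(x^*x)$ is close to $\tau(x^*x)$ for these $x$, and the F\o lner set is multiplied on the right by $\mu_i$.

At no point is a F\o lner set needed for the uniform $2$-norm. That would be a requirement of a different kind: on $C(X,M_2(\C))$ the uniform $2$-norm is equivalent to the operator norm. Our results make no assertion about amenability of $\cU(\cA)$ in either of these norms.
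\end{remark}

\section{Strong amenability}

As in Haagerup's proof of Theorem~\ref{thm:CH}, the link between means and diagonals is the non-commutative Grothendieck inequality.

\begin{theorem}[Haagerup, \cite{Haa85}] \label{thm:GT}
For every bounded bilinear form $V$ on a \Cs{} $\cA$ there are states $\varphi_1, \dots, \varphi_4$ on $\cA$ such that, for all $x,y \in \cA$,
$$|V(x,y)| \le \|V\| \big(\varphi_1(x^*x) + \varphi_2(xx^*)\big)^{1/2}\big(\varphi_3(y^*y) + \varphi_4(yy^*)\big)^{1/2}.$$
\end{theorem}

\begin{corollary} \label{cor:GT}
The function $f_V(u) = V(u,u^*)$ belongs to $\SUC$ for every bounded bilinear form $V$ on $\cA$.
\end{corollary}

\begin{proof}
With $\varphi = \varphi_1 + \dots + \varphi_4$ we have
$$|f_V(u) - f_V(v)| \le |V(u-v,u^*)| + |V(v,u^*-v^*)| \le 2\sqrt2\, \|V\| \, d_\varphi(u,v)$$
for all $u,v \in G$.
\end{proof}

\noindent Our main result answers Question~\ref{q:strong} in the affirmative. The equivalence of (i) and (ii) is Theorem~\ref{thm:Oz}, which we obtain again along the way.

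\begin{theorem} \label{thm:main}
For a unital \Cs{} $\cA$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\cA$ is nuclear and has the QTS property,
\item[\rm(ii)] $\cA$ is symmetrically amenable,
\item[\rm(iii)] $\cA$ is strongly amenable,
\item[\rm(iv)] for every finite set $\cF \subset \cA$ and every $\ep > 0$ there are unitaries $u_1, \dots, u_k \in \cA$ such that
$$\Delta = \frac{1}{2k}\sum_{j=1}^k \big(u_j \otimes u_j^* + u_j^* \otimes u_j\big)$$
satisfies $\|a\Delta - \Delta a\| < \ep$ in $\cA \pt \cA$ for all $a \in \cF$,
\item[\rm(v)] there is a mean $\nu$ on $\cU(\cA)$ with $\check\nu = \nu$ which is left and right invariant on $\SUC$,
\item[\rm(vi)] $\cU(\cA)$ is both amenable and skew-amenable in the weak topology.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (v) is Theorem~\ref{thm:two-sided}. (v) $\Rightarrow$ (vi) holds because $\SUC$ contains $\LUC$ and $\RUC$. (vi) $\Rightarrow$ (i) follows from Theorem~\ref{thm:HP}~(ii) and Theorem~\ref{thm:skew}.

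(v) $\Rightarrow$ (iv). The unitaries span $\cA$, so we may assume that $\cF \subset G$. Let $\Sigma$ be the convex hull of the elements $\frac12(u \otimes u^* + u^* \otimes u)$, $u \in G$. Take a net of averages $\mu_i$ converging to $\nu$. Replacing $\mu_i$ by $(\mu_i + \check\mu_i)/2$, we may assume that $\Delta_i = \int u \otimes u^* \, d\mu_i(u)$ belongs to $\Sigma$.

Let $V$ be a bounded bilinear form and let $a \in G$. Since $a(u \otimes u^*)a^* = au \otimes (au)^*$, Corollary~\ref{cor:GT} gives
$$\langle a\Delta_i a^* - \Delta_i, V\rangle = \mu_i({}_af_V) - \mu_i(f_V) \longrightarrow \nu({}_af_V) - \nu(f_V) = 0.$$
Thus $0$ lies in the weak closure of the convex set
$$\big\{(a\Delta a^* - \Delta)_{a \in \cF} : \Delta \in \Sigma\big\} \subset (\cA \pt \cA)^{\cF},$$
and hence in its norm closure. Note that $\|a\Delta a^* - \Delta\| = \|a\Delta - \Delta a\|$. Finally, the coefficients of $\Delta$ can be taken to be rational, and then equal, by repeating unitaries.

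(iv) $\Rightarrow$ (ii) is clear, since each such $\Delta$ is flip invariant, has norm at most $1$, and is sent to $1$ by the product map.

(iv) $\Rightarrow$ (iii). Let $D \colon \cA \to X^*$ be as in Definition~\ref{def:strong}, and let $\{\Delta_i\}$ be the approximate diagonal provided by (iv). Define a bounded linear map $\Theta \colon \cA \pt \cA \to X^*$ by $\Theta(x \otimes y) = D(x)y$. The elements $\xi_i = \Theta(\Delta_i)$ form a bounded net in the convex hull of $\{D(u)u^* : u \in G\}$. The Leibniz rule gives
$$D(a) + a\xi_i - \xi_i a = \Theta(a\Delta_i - \Delta_i a) \longrightarrow 0, \qquad a \in \cA.$$
Any weak$^*$ cluster point $\xi$ of $\{\xi_i\}$ therefore satisfies $D(a) = \xi a - a\xi$.

(iii) $\Rightarrow$ (i). The algebra $\cA$ is amenable, hence nuclear by Theorem~\ref{thm:CH}. Let $\cB$ be a non-zero quotient of $\cA$, regarded as an $\cA$-bimodule, and let $\rho$ be a state on $\cB$. Consider the derivation $D(a) = a\rho - \rho a$ into $\cB^*$, for which $D(u)u^* = u\rho u^* - \rho$. If $\xi$ is as in Definition~\ref{def:strong}, then $\rho + \xi$ is a state on $\cB$, and $a(\rho+\xi) = (\rho+\xi)a$ for all $a \in \cA$. So $\rho+\xi$ is a trace.

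(ii) $\Rightarrow$ (i). Again $\cA$ is nuclear. Symmetric amenability passes to quotients, so it suffices to show that $\cA$ has a trace. Let $\{\Delta_i\}$ be a flip invariant approximate diagonal and let $\rho$ be a state. Put $V_b(x,y) = \rho(ybx)$ and $\sigma_i(b) = \langle \Delta_i, V_b \rangle$. Then $\sigma_i$ is linear, $\sigma_i(1) \to 1$ by flip invariance, and
$$\sigma_i(ba-ab) = \langle a\Delta_i - \Delta_i a, V_b\rangle \longrightarrow 0, \qquad a,b \in \cA.$$
Hence $1$ is not a finite sum of commutators. By Pop's theorem, \cite{Pop}, every element of a traceless unital \Cs{} is such a sum. So $\cA$ has a trace.
\end{proof}

\noindent Strong amenability of a nuclear \Cs{} can thus be read off from the comparison theory of projections in its quotients. A unital \Cs{} is called \emph{stably properly infinite} if some matrix algebra over it is properly infinite.

\begin{corollary} \label{cor:general}
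For a not necessarily unital \Cs{} $\cA$, the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $\cA$ is strongly amenable,
\item[\rm(ii)] $\cA$ is nuclear, and each of its non-zero unital quotients admits a trace,
\item[\rm(iii)] $\cA$ is nuclear, and none of its non-zero unital quotients is stably properly infinite.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $\cA$ is non-unital, with unitization $\widetilde\cA$, and let $J$ be a proper closed two-sided ideal of $\widetilde\cA$. If $J \subseteq \cA$, then $\widetilde\cA/J$ has a character. Otherwise $\widetilde\cA/J \cong \cA/(\cA \cap J)$ is a unital quotient of $\cA$, and every unital quotient of $\cA$ arises in this way. Hence (ii) holds if and only if $\widetilde\cA$ is nuclear and has the QTS property. The equivalence of (i) and (ii) now follows from Theorem~\ref{thm:main}.

By Cuntz and Blackadar--Handelman, \cite{Cun}, \cite{BH}, a unital \Cs{} has a normalized $2$-quasitrace if and only if it is not stably properly infinite. By Haagerup, \cite{Haa14}, such a quasitrace is a trace when the algebra is exact. Both results are reviewed in \cite[Section 2]{MR}. Quotients of nuclear \Cs s are nuclear, so (ii) and (iii) are equivalent.
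\end{proof}

\begin{corollary} \label{cor:list} \mbox{}
\begin{enumerate}
\item[\rm(i)] A simple unital nuclear \Cs{} is strongly amenable if and only if it is stably finite. A simple non-unital nuclear \Cs{} is always strongly amenable.
\item[\rm(ii)] Every nuclear \Cs{} of stable rank one is strongly amenable.
\item[\rm(iii)] Among unital \Cs s, strong amenability is invariant under Morita equivalence.
\end{enumerate}
\end{corollary}

\begin{proof}
(i). A trace on a simple unital \Cs{} is faithful, and therefore forces stable finiteness. A stably finite algebra is not stably properly infinite. A simple non-unital \Cs{} has no non-zero unital quotient. Now use Corollary~\ref{cor:general}.

(ii). Stable rank one passes to quotients and implies stable finiteness.

(iii). Nuclearity is Morita invariant. Corresponding quotients of two Morita equivalent unital \Cs s are full corners in matrix algebras over each other, so one of them has a trace if and only if the other does.
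\end{proof}

\begin{example}
Stable finiteness in Corollary~\ref{cor:list}~(i) cannot be replaced by finiteness of a matrix algebra of any fixed size. For each $n \ge 1$, Milh\o j and R\o rdam, \cite[Theorem 4.4]{MR}, construct a simple unital separable nuclear \Cs{} $\cP_n$ such that $M_n(\cP_n)$ is finite and $M_{n+1}(\cP_n)$ is properly infinite. None of these algebras is strongly amenable, while every stabilization of one of them is. In particular, the algebras in Corollary~\ref{cor:list}~(iii) must be assumed unital, as Rosenberg already observed for $\cO_n$.
\end{example}

\end{document}
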